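# The quadratic large sieve without loss, and central derivatives at prime discriminants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the factor $(MN)^\varepsilon$ from Heath-Brown's quadratic large sieve. On dyadic ranges the inequality holds for arbitrary coefficients with an absolute constant. We deduce an unconditional asymptotic formula for the first moment of $L'(\frac12,f\otimes\chi_p)$ over primes $p$, for every holomorphic newform $f$ with trivial character. In particular, every elliptic curve over $\mathbb Q$ has infinitely many twists of rank one by quadratic fields of prime discriminant.

## 1. Introduction

Murase and Narita [MN] express the Bessel periods of an Arakawa lift through central values attached to the base changes of two newforms to an imaginary quadratic field $K$. They deduce strict positivity of these values for $K=\mathbb Q(i)$ and suitably chosen forms.

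The general problem is to prescribe the form, and to find fields $K$ for which the $L$-function vanishes to the least possible order. For the trivial character of $K$ we have $L(s,f_K)=L(s,f)L(s,f\otimes\chi_K)$, so this is a problem about quadratic twists. Its basic tool is the quadratic large sieve. We prove the sharp form of that tool, and use it to solve the odd-sign problem for prime discriminants.

Throughout, $n\sim N$ means $N<n\le 2N$, and $\sum^*$ runs over squarefree positive integers. The letters $p,\ell$ denote primes, and $\tau$ is the divisor function.

### 1.1 The large sieve

**Theorem 1.** *There is an absolute constant $C$ such that, for all $M,N\ge\frac12$ and all complex numbers $a_n$ supported on odd $n$,*
$$\sideset{}{^*}\sum_{m\sim M}\Big|\sideset{}{^*}\sum_{n\sim N}a_n\Big(\frac mn\Big)\Big|^2\le C\,(M+N)\sideset{}{^*}\sum_{n\sim N}|a_n|^2 .$$

The order $M+N$ is best possible, as one sees from a single row or column of the matrix. Summing the squared norms of the dyadic blocks gives the constant $O(M\log 2N+N\log 2M)$ for the full ranges $m\le M$, $n\le N$, where $M,N\ge1$.

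Heath-Brown [HB] proved the inequality with an extra factor $(MN)^\varepsilon$. The best previous bound for arbitrary coefficients is due to Liu [Liu]. It has the extra factor $\exp(C\log MN/\log_4MN)$, where $\log_4$ is the fourfold iterated logarithm. Liu also raised the possibility of a power of $\log MN$. X. Li [Li] obtained a bound without loss for the special coefficients $\lambda_f(n)n^{-1/2-it}$ with a smooth weight, using the functional equation of $L(s,f\otimes\chi)$.

### 1.2 Prime discriminants

For odd $p$ let $\chi_p=(\frac{\cdot}{p})$. This is the character of $\mathbb Q(\sqrt{p^*})$, where $p^*=(-1)^{(p-1)/2}p$.

Let $f$ be a holomorphic newform of weight $k$, level $q$ and trivial character. We normalize its $L$-function to have centre $\frac12$. For $p\nmid 2q$, the twist $f\otimes\chi_p$ has level $qp^2$ and root number $\epsilon(f)(\frac{-q}{p})$. This sign depends only on $p \bmod 8q$. It takes both values, because $-q$ is not a square.

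**Theorem 2.** *Let $a \bmod 8q$ be a reduced class on which the root number is $-1$. There is an explicit $c_{f,a}>0$ such that*
$$\sum_{\substack{p\le X\\ p\equiv a\ (8q)}}(\log p)\,L'(\tfrac12,f\otimes\chi_p)=c_{f,a}X\log X+O_f\big(X(\log X)^{1/2}(\log\log X)^2\big).$$
*For large $X$, we have $L'(\frac12,f\otimes\chi_p)\neq0$ for $\gg_f X/(\log X)^4$ of these primes.*

**Corollary 3.** *Let $E/\mathbb Q$ be any elliptic curve, of conductor $q$.*

1. *For $\gg_E X/(\log X)^4$ primes $p\le X$, the twist $E^{(p^*)}$ has analytic and algebraic rank one and finite Tate–Shafarevich group.*
2. *The same holds for $E^{(p)}$, provided $E^{(p)}$ has root number $-1$ for at least one prime $p\nmid 2q$.*
3. *If $E$ has analytic rank zero, then for infinitely many primes $p\equiv-1\pmod{8q}$ its Heegner point over $\mathbb Q(\sqrt{-p})$ has infinite order.*

A conjecture attributed to Silverman (see [O]) predicts that every elliptic curve has infinitely many prime twists of rank zero, and infinitely many of positive rank. Corollary 3 proves the positive-rank half for twists by $\pm p$. It proves it for twists by $+p$ whenever odd sign occurs.

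The previous results are as follows.

- Non-vanishing derivatives for unrestricted discriminants are due to Bump–Friedberg–Hoffstein [BFH] and Murty–Murty [MM].
- Hoffstein and Luo [HL] found non-vanishing central values at discriminants with a bounded number of prime factors.
- Prime twists were known under special hypotheses on the curve; see for example [O, CLTZ].
- For curves of odd conductor, Hamdar and Sabuncu [HS] recently obtained rank-one twists by sums of two squares; see also [WZ].
- The announced proof of Goldfeld's conjecture, which combines work of Smith and OpenAI (see [BT]), concerns a set of twists of density one. The primes have density zero.

The proof of Theorem 2 also gives its Eisenstein analogue.

**Theorem 4.** *For $a\in\{1,3,5,7\}$,*
$$\sum_{\substack{p\le X\\p\equiv a\ (8)}}(\log p)\,L(\tfrac12,\chi_p)^2=\frac{X(\log X)^3}{96\pi^2\big(1-(\frac2a)2^{-1/2}\big)^2}+O\big(X(\log X)^2(\log\log X)^4\big).$$

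For $a=1$, Baluyot and Pratt [BP] proved this under GRH, with error $O(X(\log X)^{11/4})$. They also report work in progress on an unconditional asymptotic by Andrade, Heath-Brown, Li, Radziwiłł and Soundararajan.

Two related problems are not settled here. One is the rank-zero half of Silverman's conjecture. The other is the non-vanishing of $L(\frac12,f\otimes\chi)L(\frac12,g\otimes\chi)$ for some quadratic $\chi$, given an arbitrary pair $f,g$ with compatible signs. For a value times a derivative, see [BT, Theorem 1.2].

### 1.3 Method

In [HB], square factors produce main terms on both sides of Poisson summation, and these terms cancel. We turn this cancellation into an exact identity, (3.3) below. It writes a diagonal matrix as a positively weighted sum of positive semidefinite kernels, among which are the kernels $(\frac m{n_1})(\frac m{n_2})$.

There are two new ingredients. The first is a self-dual local factor at the primes dividing $(n_1,n_2)$. The second is a $(-1)$-eigenfunction of the Fourier transform whose weighted sums over squares are positive. No induction is needed.

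The application follows the truncation strategy of [SY, Li] and the treatment of prime sums in [BP].

## 2. A Fourier eigenfunction

Write $\widehat F(y)=\int_{\mathbb R}F(x)e^{-2\pi ixy}dx$ and $\widetilde F(z)=\int_0^\infty F(x)x^{z-1}dx$. Put $\partial=x\frac d{dx}$.

**Lemma 5.** *There is a continuous, even, real function $F$ with $F(x)\ll(1+|x|)^{-5/4}$ and $\widehat F=-F$, such that*
$$w(x)=\sum_{c\ge1}\frac{\varphi(c)}c\,F(c^2x)$$
*is $C^2$ on $(0,\infty)$ and satisfies*
$$w>0,\qquad|\partial w|\le\tfrac32w,\qquad|\partial^2w|\le\tfrac94w.\tag{2.1}$$

*Proof.* Put $\Gamma_{\mathbb R}(z)=\pi^{-z/2}\Gamma(z/2)$ and
$$B(z)=\frac{z\,\zeta(1+2z)\,\Gamma(1+z)\,\Gamma(\frac32+z)}{(z+\frac12)^2},\qquad \widetilde F(z)=(2z-1)\,\Gamma_{\mathbb R}(z)\,B(z)\,B(1-z).$$
In the strip $-\frac12<\Re z<\frac32$, the function $\widetilde F$ is holomorphic except for a simple pole at $0$. It decays exponentially as $|\Im z|\to\infty$. For $x\ne0$ define
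$$F(x)=\frac1{2\pi i}\int_{(1/2)}\widetilde F(z)|x|^{-z}dz .$$
This is real and even. Moving the line to $\Re z=-\frac14$ shows that $F$ extends continuously to $0$. Moving it to $\Re z=\frac54$ gives the decay.

For even functions in $L^1\cap L^2$, the local functional equation on $\Re z=\frac12$ reads
$$\frac{\widetilde{\widehat F}(z)}{\Gamma_{\mathbb R}(z)}=\frac{\widetilde F(1-z)}{\Gamma_{\mathbb R}(1-z)}.$$
Since $\widetilde F/\Gamma_{\mathbb R}$ is odd under $z\mapsto1-z$, we get $\widehat F=-F$.

The function $w$ is continuous and integrable on $(0,\infty)$. On $\Re z=1$ its Mellin transform is $\widetilde F(z)\zeta(2z)/\zeta(1+2z)$. In terms of Riemann's function $\xi(s)=(s-1)\pi^{-s/2}\Gamma(1+\frac s2)\zeta(s)$, this is
$$\widetilde w(z)=\pi^{3/2}\cdot\frac{\xi(2z)\cdot\xi(3-2z)\cdot\pi^{-z/2}\Gamma(1+\frac z2)\cdot\Gamma(\frac32+z)\cdot\Gamma(2-z)}{\big((z+\frac12)(\frac32-z)\big)^2}.\tag{2.2}$$

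By Riemann's classical formula, $\xi=\widetilde\Theta$ on all of $\mathbb C$, where
$$\Theta(x)=2\sum_{n\ge1}(2\pi^2n^4x^4-3\pi n^2x^2)e^{-\pi n^2x^2},\qquad\Theta(1/x)=x\Theta(x).$$
Every term is positive for $x\ge1$, so $\Theta>0$ on $(0,\infty)$. The five factors in the numerator of (2.2) are therefore the Mellin transforms of the positive integrable functions
$$\tfrac12\Theta(x^{1/2}),\qquad\tfrac12x^{-3/2}\Theta(x^{-1/2}),\qquad2\pi x^2e^{-\pi x^2},\qquad x^{3/2}e^{-x},\qquad x^{-2}e^{-1/x}.$$
Also, $((z+\frac12)(\frac32-z))^{-1}$ is the Mellin transform of $\rho(x)=\frac12\min(x^{1/2},x^{-3/2})$.

Hence $w=\rho*\rho*v$, where $*$ is multiplicative convolution and $v$ is positive and integrable. So $w>0$. The function $\rho$ is locally Lipschitz, $x\rho(x)$ is bounded, and $|\partial\rho|\le\frac32\rho$ almost everywhere. It follows that $\partial w=(\partial\rho)*\rho*v$ and $\partial^2w=(\partial\rho)*(\partial\rho)*v$ are continuous and satisfy (2.1). ∎

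For $Y>0$ put
$$F_Y(x)=F(x/Y)+YF(Yx),\qquad w_Y(x)=w(x/Y)+Yw(Yx).$$
Then $\widehat{F_Y}=-F_Y$ and $w_Y(x)=\sum_c\frac{\varphi(c)}cF_Y(c^2x)$. The function $w_Y$ also satisfies (2.1).

## 3. Proof of Theorem 1

### 3.1 A self-dual kernel

Let $n_1,n_2$ be odd and squarefree, with $n_1\equiv n_2\pmod4$. Put $g=(n_1,n_2)$ and $n_0=n_1n_2/g^2$. Then $n_0$ is squarefree, coprime to $g$, and $\equiv1\pmod4$. For $k\in\mathbb Z$ define
$$\Phi_{n_1,n_2}(k)=\Big(\frac k{n_0}\Big)\prod_{p\mid g}\phi_p(k),\qquad\phi_p(k)=\mathbf 1_{p\nmid k}+p\,\mathbf 1_{p^2\mid k},$$
with $(\frac k1)=1$ for all $k$. This function is even and has period $n_1n_2$.

Write $e(x)=e^{2\pi ix}$. For every $h\in\mathbb Z$, Gauss's theorem and the formula for Ramanujan sums give
$$\sum_{k\bmod n_0}\Big(\frac k{n_0}\Big)e\Big(\frac{hk}{n_0}\Big)=\sqrt{n_0}\,\Big(\frac h{n_0}\Big),$$
$$\sum_{k\bmod p^2}\phi_p(k)\,e\Big(\frac{hk}{p^2}\Big)=p^2\mathbf 1_{p^2\mid h}-p\,\mathbf 1_{p\mid h}+p=p\,\phi_p(h).$$
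Each $\phi_p$ is invariant under multiplication by units, and $(\frac{g^2}{n_0})=1$. The Chinese remainder theorem therefore gives
$$\sum_{k\bmod n_1n_2}\Phi_{n_1,n_2}(k)\,e\Big(\frac{hk}{n_1n_2}\Big)=\sqrt{n_1n_2}\;\Phi_{n_1,n_2}(h).$$

Poisson summation applies to $F_Y$, since $F_Y$ and its Fourier transform are continuous and $O((1+|x|)^{-5/4})$. It shows that $\sum_{k\in\mathbb Z}\Phi_{n_1,n_2}(k)F_Y(k/\sqrt{n_1n_2})$ equals its own negative, and so vanishes. As $\Phi_{n_1,n_2}(0)=n_1\mathbf 1_{n_1=n_2}$, we obtain
$$\sum_{k\ge1}\Phi_{n_1,n_2}(k)\,F_Y\Big(\frac k{\sqrt{n_1n_2}}\Big)=-\tfrac12F(0)(1+Y)\,n_1\mathbf 1_{n_1=n_2}.\tag{3.1}$$

### 3.2 Positivity

Fix a squarefree $m\ge1$. For each prime $p$, let $\chi=(\frac mp)$ if $p$ is odd and $\chi=0$ if $p=2$. Define matrices indexed by $\{0,1\}$:
$$R_p=\begin{pmatrix}1&\chi\\\chi&\chi^2\end{pmatrix},\qquad J_p=\begin{pmatrix}1&0\\0&p\end{pmatrix},$$
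$$H_{p,0}=R_p,\qquad H_{p,j}=p^{1-j}\big(J_p-(1-\tfrac1p)R_p\big)\quad(j\ge1).$$
All the $H_{p,j}$ are positive semidefinite. This is clear for $j=0$. The matrix $H_{p,1}$ has upper left entry $1/p$ and determinant $1-(1-\frac1p)\chi^2>0$, and the others are positive multiples of it.

For $v\ge1$, summing a geometric series gives
$$H_{p,v}+\Big(1-\frac1p\Big)\sum_{0\le j<v}H_{p,j}=H_{p,1}+\Big(1-\frac1p\Big)R_p=J_p.\tag{3.2}$$

Let $v_p$ be the $p$-adic valuation. For $b\ge1$ put
$$H^{m,b}(n_1,n_2)=\prod_pH_{p,v_p(b)}\big(v_p(n_1),v_p(n_2)\big).$$
By the Schur product theorem, $H^{m,b}$ is a positive semidefinite matrix on any finite set of odd squarefree integers. For fixed $n_1,n_2$, the entry is bounded uniformly in $m$ and $b$. For $b=1$ we have
$$H^{m,1}(n_1,n_2)=\Big(\frac m{n_1}\Big)\Big(\frac m{n_2}\Big).$$

Comparing the factors at each prime shows that
$$\Phi_{n_1,n_2}(ma^2)=\prod_{p\nmid a}R_p\big(v_p(n_1),v_p(n_2)\big)\prod_{p\mid a}J_p\big(v_p(n_1),v_p(n_2)\big).$$
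By (3.2), this equals $\sum_{bc=a}\frac{\varphi(c)}cH^{m,b}(n_1,n_2)$.

Now write $k=ma^2$ in (3.1), insert this expression, and sum over $c$. All the sums converge absolutely. The result is the exact identity
$$\boxed{\ \sideset{}{^*}\sum_{m\ge1}\ \sum_{b\ge1}H^{m,b}(n_1,n_2)\,w_Y\Big(\frac{mb^2}{\sqrt{n_1n_2}}\Big)=-\tfrac12F(0)(1+Y)\,n_1\mathbf 1_{n_1=n_2}.\ }\tag{3.3}$$

### 3.3 Removing the dependence of the weight on $n_1,n_2$

Take $Y=M/N$ and $\delta=\frac1{20}$. Partition the odd squarefree $n\sim N$ into at most $14$ sets $I$. We choose each $I$ to lie in one class modulo $4$ and in one interval $[T,e^{2\delta}T]$ with $N\le T\le2N$. By Cauchy–Schwarz, it suffices to treat coefficients supported on one such $I$.

Define real symmetric matrices on $I\times I$ by
$$G(u)=\sideset{}{^*}\sum_m\sum_bw_Y\big(e^{-u}mb^2/T\big)\,H^{m,b}.$$
The series converges because $w_Y(x)\ll_Yx^{-5/4}$. By (2.1), it may be differentiated twice termwise.

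For $0\le u\le2\delta$, (2.1) also shows that the first two derivatives of each scalar weight are, in absolute value, at most $\frac94e^{3\delta}<3$ times its value at $u=0$. Every $H^{m,b}$ is positive semidefinite. So $-3G(0)\le G^{(j)}(u)\le3G(0)$ as quadratic forms, for $j=1,2$. In operator norm this gives
$$\|G'(u)\|,\ \|G''(u)\|\le3\|G(0)\|\qquad(0\le u\le2\delta).\tag{3.4}$$

Put $u(n)=\frac12\log(n/T)\in[0,\delta]$. Let $\Delta$ be the diagonal matrix on the right of (3.3), so that $\|\Delta\|\le|F(0)|(M+N)$. Identity (3.3) says that
$$\Delta_{n_1,n_2}=G\big(u(n_1)+u(n_2)\big)_{n_1,n_2}.$$
Every $C^2$ function $h$ satisfies
$$h(u_1+u_2)=h(0)+\int_0^{u_1}h'(s)\,ds+\int_0^{u_2}h'(t)\,dt+\int_0^{u_1}\!\!\int_0^{u_2}h''(s+t)\,dt\,ds.$$
Let $P_s$ be the coordinate projection onto $\{n\in I:u(n)>s\}$. Applying the last formula to each entry gives
$$\Delta=G(0)+\int_0^\delta\big(P_sG'(s)+G'(s)P_s\big)\,ds+\int_0^\delta\!\!\int_0^\delta P_sG''(s+t)P_t\,dt\,ds.$$
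By (3.4), $\|G(0)\|\le\|\Delta\|+3(2\delta+\delta^2)\|G(0)\|$. Since $3(2\delta+\delta^2)<\frac12$, we conclude that
$$\|G(0)\|\le2|F(0)|(M+N).$$

Finally, discard from $G(0)$ all terms except those with $b=1$ and $m\sim M$. For these terms $m/(YT)\in[\frac12,2]$, so $w_Y(m/T)\ge w_0$, where $w_0=\min_{[1/2,2]}w>0$. Hence
$$w_0\sideset{}{^*}\sum_{m\sim M}\Big|\sum_{n\in I}a_n\Big(\frac mn\Big)\Big|^2\le2|F(0)|(M+N)\sum_{n\in I}|a_n|^2 .$$
This proves Theorem 1. ∎

## 4. Real characters over primes

We first allow non-squarefree $n$.

**Lemma 6.** *If $\alpha_n$ is supported on odd $n$, $|\alpha_n|\le1$ and $R,N\ge\frac12$, then*
$$\sideset{}{^*}\sum_{r\sim R}\Big|\sum_{n\sim N}\alpha_n\Big(\frac rn\Big)\Big|^2\ll(R+N)N\log^2(4N).$$

*Proof.* Write $n=s^2t$ with $t$ squarefree, so that $(\frac rn)=\mathbf 1_{(r,s)=1}(\frac rt)$. By Theorem 1, the part with a given $s\le\sqrt{2N}$ has $\ell^2$-norm $\ll((R+N)N)^{1/2}/s$ in the variable $r$. Sum over $s$. ∎

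Fix a multiple $Q$ of $8$ and a reduced class $a\bmod Q$. Let $X$ be large and put $\mathcal L=\log X$. For $0\le\Re z\le1$ define
$$\Psi_z(r)=\sum_{\substack{p\sim X\\p\equiv a\ (Q)}}\Big(\frac rp\Big)(\log p)\Big(\frac pX\Big)^z.$$
Theorem 1 gives at once
$$\sideset{}{^*}\sum_{r\sim R}|\Psi_z(r)|^2\ll(R+X)X\mathcal L.\tag{4.1}$$
The next estimate holds for conductors within a power of $\log X$ of $X$.

**Proposition 7.** *For every $B>0$ there is $A>0$ such that, for $\frac12\le R\le X\mathcal L^{-A}$,*
$$\sideset{}{^*}\sum_{r\sim R,\ r\nmid Q}\tau(r)^2|\Psi_z(r)|\ll_{B,Q}(1+|z|)R^{1/2}X\mathcal L^{-B}.$$

*Proof.* Put $U=\mathcal L^{A/3}$, so that $R\le X/U^3$. We first prove that
$$\sideset{}{^*}\sum_{r\sim R,\ r\nmid Q}|\Psi_z(r)|\ll(1+|z|)R^{1/2}X\mathcal L^5U^{-1/2}.\tag{4.2}$$

Detect the congruence by characters $\psi\bmod Q$. A squarefree $r\nmid Q$ has an odd prime factor not dividing $Q$. So $n\mapsto\psi(n)(\frac rn)$ is a non-principal character modulo $Qr$.

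If $R\le U$, the Siegel–Walfisz theorem and partial summation give $\Psi_z(r)\ll(1+|z|)X/U$. This implies (4.2).

Now let $U<R\le X/U^3$. Replace the sum over primes by a sum weighted with the von Mangoldt function $\Lambda$. The total cost is $O(RX^{1/2})$, which is acceptable. For $n>U$, Vaughan's identity reads
$$\Lambda=\mu_{\le U}*\log-\mu_{\le U}*\Lambda_{\le U}*1+\mu_{>U}*(\Lambda_{>U}*1),$$
where $*$ is now Dirichlet convolution.

By Pólya–Vinogradov and partial summation, the first two terms contribute $O((1+|z|)U^2R^{1/2}\mathcal L^2)$ for each $r$. Their total is $O((1+|z|)R^{1/2}X\mathcal L^2/U)$.

Split the third term into $O(\mathcal L)$ bilinear sums over $n_1\sim N_1$ and $n_2\sim N_2$. Here $N_1N_2\asymp X$ and $U\le N_i\ll X/U$. The two coefficient sequences are $O(1)$ and $O(\mathcal L)$. The factor $(n_1n_2/X)^z$ is a product of bounded functions of $n_1$ and of $n_2$.

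It remains to separate the condition $n_1n_2\sim X$. On integers $n$, the indicator of $n\sim X$ agrees with a trapezoidal function of $\log n$ whose ramps have width $\asymp1/X$. The Fourier transform of this function is $O(\min(1,|y|^{-1},X|y|^{-2}))$. Fourier inversion therefore separates the variables at a cost $O(\mathcal L)$.

By Cauchy–Schwarz in $r$ and Lemma 6, the third term contributes
$$\ll\mathcal L^5\max_{N_1,N_2}\big(X(R+N_1)(R+N_2)\big)^{1/2}\ll\mathcal L^5R^{1/2}X\Big(\frac RX+\frac1U+\frac1R\Big)^{1/2}.$$
This proves (4.2).

To insert the divisor weight, use Hölder's inequality:
$$\sum\tau^2|\Psi_z|\le\Big(\sum|\Psi_z|\Big)^{1/2}\Big(\sum|\Psi_z|^2\Big)^{1/4}\Big(\sum\tau^8\Big)^{1/4}.$$
By (4.1), (4.2) and $\sum_{r\sim R}\tau(r)^8\ll R\mathcal L^{255}$, this is $\ll(1+|z|)R^{1/2}X\mathcal L^{67}U^{-1/4}$. Take $A=12(B+67)$. ∎

## 5. Proof of Theorems 2 and 4

We treat the two theorems together. In both cases $Q=8q$ and $p\equiv a\pmod Q$. Implied constants may depend on $f$.

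**Case I (Theorem 2).** Let $V(p)=L'(\frac12,f\otimes\chi_p)$, and let $\lambda(n)$ be the normalized Hecke eigenvalues of $f$. Put
$$j=2,\qquad\nu=0,\qquad\gamma(z)=\Big(\frac{\sqrt q}{2\pi}\Big)^z\frac{\Gamma(\frac k2+z)}{\Gamma(\frac k2)}.$$

**Case II (Theorem 4).** Let $V(p)=L(\frac12,\chi_p)^2$, $\lambda=\tau$ and $q=1$. Define $\mathfrak a\in\{0,1\}$ by $\chi_p(-1)=(-1)^{\mathfrak a}$. Put
$$j=1,\qquad\nu=3,\qquad\gamma(z)=\pi^{-z}\,\frac{\Gamma(\frac14+\frac{\mathfrak a+z}2)^2}{\Gamma(\frac14+\frac{\mathfrak a}2)^2}.$$

We use the following standard facts (see [IK, Chapters 5 and 14]).

- We have $|\lambda(n)|\le\tau(n)$, and $|\lambda(\ell)|\le1$ for $\ell\mid q$ (Deligne, Atkin–Lehner).
- We have $\sum_{n\le x}\lambda(n)^2\ll x(\log2x)^\nu$ for $x\ge1$ (Rankin–Selberg in Case I).
- The function $L(s,\mathrm{sym}^2f)$ is entire, has polynomial growth in vertical strips, and is positive at $s=1$ (Shimura, Gelbart–Jacquet).

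### 5.1 Grouping by squarefree kernel

Shifting the contour and applying the functional equation gives the usual formula
$$V(p)=\frac1{\pi i}\int_{(1)}\gamma(z)\,p^z\sum_{n\ge1}\frac{\lambda(n)\chi_p(n)}{n^{1/2+z}}\,\frac{dz}{z^j}.$$
Write $n=rs^2$ with $r$ squarefree. Replacing $\chi_p(n)$ by $(\frac rp)$ changes only the terms with $p\mid s$, and costs $O(p^{-2})$.

For $\ell\nmid q$, the Hecke relations give
$$\sum_{i\ge0}\lambda(\ell^{2i})t^i=\frac{1+t}{(1+t)^2-\lambda(\ell)^2t},\qquad\sum_{i\ge0}\lambda(\ell^{2i+1})t^i=\frac{\lambda(\ell)}{(1+t)^2-\lambda(\ell)^2t}.$$
For $\ell\mid q$ we have $\lambda(\ell^i)=\lambda(\ell)^i$. Hence $\sum_s\lambda(rs^2)s^{-1-2z}=D(z)c_r(z)$, where
$$D(z)=\sum_{s\ge1}\frac{\lambda(s^2)}{s^{1+2z}},\qquad c_r(z)=\lambda(r)\prod_{\ell\mid r,\ \ell\nmid q}(1+\ell^{-1-2z})^{-1}.$$

In Case I, $D(z)$ equals $L(1+2z,\mathrm{sym}^2f)/\zeta(2+4z)$ up to Euler factors at $q$. In Case II it equals $\zeta(1+2z)^3/\zeta(2+4z)$. In both cases $z^\nu D(z)$ is holomorphic and of polynomial growth for $-\frac18\le\Re z\le1$. Since $\gamma$ decays exponentially and $j+\nu\ge2$,
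$$\int_{(\sigma)}|\gamma(z)D(z)|\,(1+|z|)\,\frac{|dz|}{|z|^j}\ll\sigma^{1-j-\nu}\qquad(0<\sigma\le1).\tag{5.1}$$

We have shown that
$$V(p)=\sideset{}{^*}\sum_r\Big(\frac rp\Big)\beta_r(p)+O(p^{-2}),\qquad\beta_r(p)=\frac1{\pi i}\int_{(\sigma)}\gamma(z)D(z)\,\frac{c_r(z)\,p^z}{r^{1/2+z}}\,\frac{dz}{z^j}.\tag{5.2}$$
For each $r$, we may choose any $\sigma\in(0,1]$.

For $\Re z\ge0$ we have $|c_r(z)|\le|\lambda(r)|\,r/\varphi(r)\le\tau(r)^2$. We also have
$$\sideset{}{^*}\sum_{r\sim R}|c_r(z)|^2\ll R(\log4R)^\nu.\tag{5.3}$$
To see this, use $(r/\varphi(r))^2\le\prod_{\ell\mid r}(1+6/\ell)=\sum_{d\mid r}6^{\omega(d)}/d$, where $\omega(d)$ counts the prime factors of $d$. The left side of (5.3) is then at most
$$\sideset{}{^*}\sum_{d\le2R}\frac{6^{\omega(d)}\lambda(d)^2}d\sum_{n\le2R/d}\lambda(n)^2\ll R(\log4R)^\nu\sum_d\frac{24^{\omega(d)}}{d^2},$$
and the last series converges.

### 5.2 The error terms

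Multiply (5.2) by $\log p$ and sum over $p\sim X$ with $p\equiv a\pmod Q$. For $R=\frac12,1,2,4,\dots$, the terms with $r\sim R$ and $r\nmid Q$ contribute
$$S(R)=\frac1{\pi i}\int_{(\sigma)}\gamma(z)D(z)X^z\sideset{}{^*}\sum_{r\sim R,\ r\nmid Q}\frac{c_r(z)\Psi_z(r)}{r^{1/2+z}}\,\frac{dz}{z^j}.$$

Take $A$ from Proposition 7 with $B=5$. For $R\le X\mathcal L^{-A}$, choose $\sigma=1/\mathcal L$. Proposition 7 and (5.1) give $S(R)\ll X\mathcal L^{-2}$. These $R$ contribute $O(X/\mathcal L)$ in total.

For every $R$, Cauchy–Schwarz together with (4.1), (5.1) and (5.3) gives
$$S(R)\ll\sigma^{1-j-\nu}(X/R)^\sigma(\log4R)^{\nu/2}\big((R+X)X\mathcal L\big)^{1/2}.$$
There are $O(\log\mathcal L)$ values of $R$ with $X\mathcal L^{-A}<R\le X$. For these choose $\sigma=1/\log\mathcal L$, so that $(X/R)^\sigma\ll1$. For $R>X$ choose $\sigma=1$; the sum over $R$ then converges geometrically. Altogether,
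$$\sum_R|S(R)|\ll X\mathcal L^{(\nu+1)/2}(\log\mathcal L)^{j+\nu}.\tag{5.4}$$
This is the error term claimed in each theorem.

### 5.3 The main terms

It remains to treat the squarefree $r\mid Q$. For $\ell\mid Q$, the sign $\eta_\ell=(\frac\ell p)$ depends only on $a$. These $r$ contribute
$$\frac1{\pi i}\int_{(1)}\gamma(z)\,p^zZ(z)\,\frac{dz}{z^j}$$
to $V(p)$, where
$$Z(z)=\frac{L^Q(1+2z,\mathrm{sym}^2f)}{\zeta^Q(2+4z)}\prod_{\ell\mid Q}\Big(1-\frac{\eta_\ell\lambda(\ell)}{\ell^{1/2+z}}+\frac{\mathbf 1_{\ell\nmid q}}{\ell^{1+2z}}\Big)^{-1}.$$
The superscript $Q$ removes the Euler factors at primes dividing $Q$. In Case II the numerator is to be read as $\zeta^Q(1+2z)^3$. Moving the line to $\Re z=-\frac18$ gives
$$2\operatorname*{Res}_{z=0}\frac{\gamma(z)p^zZ(z)}{z^j}+O(p^{-1/8}).$$

In Case I this equals $2Z(0)\log p+O(1)$. Every factor of $Z(0)$ is positive, by the facts listed above.

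In Case II we have $Z(z)\sim(1-\eta_2/\sqrt2)^{-2}/(8\pi^2z^3)$ as $z\to0$. The contribution is therefore
$$\frac{(\log p)^3}{24\pi^2(1-\eta_2/\sqrt2)^2}+O(\log^2p).$$

Combine these formulas with (5.4), sum over the dyadic ranges of $p$, and apply the prime number theorem modulo $Q$. This proves Theorem 4. It also proves the asymptotic formula of Theorem 2, with
$$c_{f,a}=\frac{2Z(0)}{\varphi(8q)}>0.$$

### 5.4 Counting non-vanishing twists

Consider Case I. A matrix and its transpose have the same norm. So Theorem 1, (5.1) and (5.3) give
$$\Big(\sum_{p\sim X}\Big|\sideset{}{^*}\sum_{r\sim R}\Big(\frac rp\Big)\beta_r(p)\Big|^2\Big)^{1/2}\ll\sigma^{-1}(X/R)^\sigma(R+X)^{1/2}.$$
Take $\sigma=1/\mathcal L$ for $R\le X$ and $\sigma=1$ for $R>X$. Summing over $R$ gives
$$\sum_{p\sim X,\ p\equiv a\ (Q)}|V(p)|^2\ll X\mathcal L^4.$$
By §§5.2–5.3, the sum of $(\log p)V(p)$ over the same primes is $\gg X\mathcal L$. Cauchy–Schwarz now shows that $V(p)\ne0$ for $\gg X/\mathcal L^4$ of them. This completes the proof of Theorem 2. ∎

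### 5.5 Proof of Corollary 3

By modularity [BCDT], $E$ corresponds to a newform $f$ of weight $2$, and $E^{(p^*)}$ corresponds to $f\otimes\chi_p$. By Gross–Zagier and Kolyvagin [GZ, K], an elliptic curve over $\mathbb Q$ of analytic rank one has rank one and finite Tate–Shafarevich group. So Theorem 2 gives (1).

For (2), let $p_0\nmid2q$ be a prime for which $E^{(p_0)}$ has root number $-1$. Apply Theorem 2 to the class of $p_0$, using the curve $E$ if $p_0\equiv1\pmod4$ and the curve $E^{(-1)}$ if $p_0\equiv3\pmod4$.

For (3), let $p\equiv-1\pmod{8q}$. Every prime dividing $q$ splits in $K=\mathbb Q(\sqrt{-p})$, and $f\otimes\chi_p$ has root number $-1$. By Theorem 2, $L(s,f_K)$ has a simple central zero for infinitely many such $p$. By the Gross–Zagier formula, the Heegner point then has non-zero height. ∎
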